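\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\thepart}{\Roman{part}}

\begin{document}

\title{Entropic hypocoercivity without bounded Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the kinetic Fokker--Planck equation in a potential whose Hessian is bounded
below, exponential decay of the entropy is shown to be equivalent to the
logarithmic Sobolev inequality. The rate is dimension-free and optimal up to a
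numerical factor, for all values of the parameters. A second criterion involves
no second derivatives. Counterexamples show that the logarithmic Sobolev
inequality is no longer sufficient if the Hessian is allowed to grow, however
slowly.
\end{abstract}

\maketitle

\section*{Introduction}

The model problem of hypocoercivity is the kinetic Fokker--Planck equation
\[
\partial_t f+v\cdot\nabla_x f-\nabla V(x)\cdot\nabla_v f
=\gamma\,\nabla_v\cdot(\nabla_v f+vf),\qquad (x,v)\in\R^n\times\R^n .
\]
Its diffusion acts on the velocity only, and one would like to know which
properties of the potential $V$ force exponential convergence to equilibrium.
Villani's memoir~\cite{V} gives two answers. In $L^2$ it is enough that $e^{-V}$
satisfy a Poincar\'e inequality and that $|\nabla^2V|\le C(1+|\nabla V|)$
\cite[Theorem~35]{V}. In the sense of entropy it is enough that $e^{-V}$ satisfy
a logarithmic Sobolev inequality and that all derivatives of $V$ of order two and
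higher be \emph{bounded} \cite[Theorems~28 and~39]{V}. The first open problem
listed in \cite[Section~9]{V} is to relax the bound on the Hessian.

Since then there has been progress in three directions.
\smallskip

- By a {\bf method of multipliers}, Cattiaux, Guillin, Monmarch\'e and
Zhang~\cite{CGMZ} allow the Hessian to grow like a power of $V$. In exchange they
need a stronger, weighted logarithmic Sobolev inequality, and their rate depends
on the dimension.
\smallskip

- By {\bf optimal transport}, Lu~\cite{Lu} obtained a sharp dimension-free rate
for convex potentials; see also~\cite{LL1}. Li and Lu~\cite{LL2} extended this to
$\nabla^2V\ge-KI$, provided that $K$ is \emph{smaller} than the constant in
Talagrand's inequality for $e^{-V}$. This is the closest result to ours. Its
smallness condition rules out, for instance, a deep double well.
\smallskip

- In the {\bf $L^2$ theory}, it is known that a Poincar\'e inequality and an
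arbitrary lower bound on the Hessian give a dimension-free rate~\cite{CLW,FLL}.
As reported in \cite[Section~2.1]{YWZ}, Lu and Luo have treated the R\'enyi
divergence of order two under a logarithmic Sobolev inequality and such a lower
bound, with a rate depending on the initial datum.
\smallskip

The statement one would most like to have is that the logarithmic Sobolev
inequality suffices by itself, or at least together with the growth condition of
the $L^2$ theorem. This paper determines how much of that statement is true.
There are two conclusions:
\smallskip

1. It is true if the Hessian is bounded \emph{below}, by any constant.
\smallskip

2. It is false if the Hessian is allowed to grow, at any prescribed rate.
\smallskip

The paper has three parts.

Part~\ref{partI} treats potentials with $\nabla^2V\ge-KI$ and logarithmic Sobolev
constant $\lambda$. The entropy decays at a rate of order
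$\gamma\lambda/(\gamma^2+\lambda+K)$, with no relation imposed between the three
parameters. Conversely, entropy decay implies the logarithmic Sobolev inequality.

Part~\ref{partII} makes no assumption on the Hessian. Under mild conditions on
$V$ and $\nabla V$, the entropy decays exponentially if and only if the mean
energy does. This covers potentials growing like $|x|^p$, $p\ge2$, with arbitrary
second derivatives.

Part~\ref{partIII} shows that the rate of Part~\ref{partI} is optimal, and
contains the counterexamples. One of them also disproves, for general smooth
potentials, the conjecture of Helffer and Nier~\cite{HN} on compactness of the
resolvent.

\part{Semiconvex potentials}\label{partI}

As in~\cite{V}, the proof consists in adding a correction to the entropy. Here the
correction is the time derivative of the {\bf Moreau--Yosida regularization} of
the spatial entropy in Wasserstein space.

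\section{Notation}

Throughout, $\gamma>0$, and $V\in C^\infty(\R^n)$ is bounded below with
$e^{-V}$ integrable. Let $\nu$ be the probability measure proportional to
$e^{-V}dx$, let $M$ be the standard Gaussian measure on $\R^n_v$, and let
$\mu=\nu\otimes M$. In Parts~\ref{partI} and~\ref{partII} we normalize
$\int e^{-V}=1$. Measures are identified with their Lebesgue densities when these
exist. The norm $\|\cdot\|$ of a matrix is its operator norm.

The solution $f_t$ with initial probability measure $f_0$ is the law of
$Z_t=(X_t,U_t)$, where
\[
dX_t=U_t\,dt,\qquad dU_t=-\nabla V(X_t)\,dt-\gamma U_t\,dt+\sqrt{2\gamma}\,dB_t .
\]
We write $\cL$ for the generator of this process and $P_t$ for its semigroup, so
that $f_t=f_0P_t$. The energy
\[
E(x,v)=1+V(x)-\inf V+\frac{|v|^2}2
\]
satisfies $\cL E=\gamma(n-|v|^2)$. Hence the process does not explode, and
$P_tE\le E+\gamma nt$. The measure $\mu$ is invariant, and the adjoint $P_t^*$ in
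$L^2(\mu)$ is the conjugate of $P_t$ by $v\mapsto-v$. If $f_0=h_0\mu$ then
$f_t=(P_t^*h_0)\mu$. In the notation of~\cite{V}, $P_t^*=e^{-tL}$ with $L=A^*A+B$,
$A=\sqrt\gamma\,\nabla_v$, $B=v\cdot\nabla_x-\nabla V\cdot\nabla_v$.

The relative entropy and the Fisher information are
\[
H_\mu(h\mu)=\int h\log h\,d\mu,\qquad I_\mu(h\mu)=\int\frac{|\nabla h|^2}{h}\,d\mu ,
\]
and similarly for other reference measures. The entropy is convex, jointly weakly
lower semicontinuous in its two arguments, and nonincreasing along solutions. It is
the Legendre transform of $u\mapsto\log\int e^u\,d\mu$; in particular
\begin{equation}\label{legendre}
\int u\,df\le H_\mu(f)+\log\int e^u\,d\mu .
\end{equation}
We say that $\nu$ satisfies $\mathrm{LSI}(\lambda)$ if $H_\nu\le I_\nu/(2\lambda)$.
This implies $\int e^{c|x|^2}d\nu<\infty$ for some $c>0$. For standard facts about
this inequality we refer to~\cite{BGL}.

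Let $\rho_t$ be the law of $X_t$. We split $H(t)=H_\mu(f_t)$ as
\[
H=H_x+H_v,\qquad H_x=H_\nu(\rho_t),\qquad
H_v=\int H_M\bigl(f_t(\cdot\,|x)\bigr)\,\rho_t(dx).
\]
Let $m(t,x)$ and $\Sigma(t,x)$ be the mean and the covariance of the conditional
law $f_t(\cdot\,|x)$. Since Gaussians minimize $H_M$ for given mean and covariance,
\begin{equation}\label{gauss}
\int|m|^2\rho_t\le\int\bigl(|m|^2+\tr\Sigma-n-\log\det\Sigma\bigr)\rho_t\le2H_v .
\end{equation}

\begin{Def}
The \emph{half-life} $T_\gamma(V)$ is the infimum of the times $t$ such that
$H_\mu(f_t)\le\frac12H_\mu(f_0)$ for all $f_0$. The equation is
\emph{hypocoercive in entropy} if $T_\gamma(V)<\infty$; equivalently, if
$H_\mu(f_t)\le Ce^{-ct}H_\mu(f_0)$ with $C,c>0$ independent of $f_0$.
\end{Def}

\section{Basic theorem}

\begin{Thm}\label{thmmain}
Assume that $\nabla^2V\ge-KI$ for some $K\ge0$.

(i) If $\nu$ satisfies $\mathrm{LSI}(\lambda)$, then for all $f_0$ and all $t>0$,
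\begin{equation}\label{main}
H_\mu(f_t)\le\exp\left(-\frac{\gamma\lambda\,t}
{56\bigl(\sqrt{\gamma^2+\lambda+K}+2\pi/t\bigr)^2}\right)H_\mu(f_0).
\end{equation}
In particular
\[
T_\gamma(V)\le50\,\frac{\gamma^2+\lambda+K}{\gamma\lambda}.
\]

(ii) Conversely, if $T=T_\gamma(V)$ is finite for one value of $\gamma$, then
$\nu$ satisfies $\mathrm{LSI}(\lambda)$ with
$\lambda=K/\bigl(2\sinh^2(\sqrt K\,T)\bigr)$, to be read as $1/(2T^2)$ if $K=0$.
\end{Thm}

\begin{Rk}
The choice $\gamma=\sqrt{\lambda+K}$ gives a rate of order
$\lambda/\sqrt{\lambda+K}$. This is the entropic counterpart of the $L^2$ rate
of~\cite{CLW}. For $K=0$, part~(ii) is an entropic counterpart of the lower bound
on relaxation times in~\cite{EL}.
\end{Rk}

\begin{Rk}
Li and Lu~\cite{LL2} assume $W_2^2(\cdot,\nu)\le(2/\varrho)H_\nu$ with
$\alpha=1-K/\varrho>0$, where $W_2$ is the Wasserstein distance. They obtain the
exponent $c\alpha^2\min(\varrho\gamma t^3,\gamma t,\varrho t/\gamma)$. Their
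hypothesis implies $\mathrm{LSI}(\alpha^2\varrho/4)$ by~\cite{OV}, so \eqref{main}
contains their decay estimate, up to the numerical constant.\footnote{Our standing
assumption $\inf V>-\infty$ costs nothing here. For large $|x|$ and
$\theta=|x|^{-2}$, semiconvexity on the segments from $x$ to the unit ball gives
$V\le(1-\theta)V(x)+C$ on the ball $B((1-\theta)x,\theta)$. The Gaussian tails of
$\nu$ then force $V(x)\to+\infty$.}
\end{Rk}

\subsection{Heuristics and strategy}

For a fixed measure $\sigma$, the function $D(t)=\frac12W_2^2(\rho_t,\sigma)$
satisfies
\begin{equation}\label{evi}
D''+\gamma D'\le2H_v-H_x+H_\nu(\sigma)+KD .
\end{equation}
This is the kinetic evolution variational inequality of Li and Lu~\cite{LL2},
which grew out of~\cite{Lu}. With $\sigma=\nu$, the good term $-H_x$ has to absorb
$KD$, and this is the origin of the smallness condition on $K$.

We shall instead let $\sigma$ follow $\rho_t$, by taking for $\sigma$ one step of
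length $\tau$ of the Jordan--Kinderlehrer--Otto scheme~\cite{JKO} started at
$\rho_t$. Then $H_x-H_\nu(\sigma)\ge D/\tau$, which dominates $KD$ when $\tau$ is
small. The logarithmic Sobolev inequality, applied to $\sigma$, shows that the same
difference also controls a fraction of $H_x$. The scheme plays the role of the
resolvent in the $L^2$ method of Dolbeault, Mouhot and Schmeiser~\cite{DMS}. Since
$\sigma$ now depends on time, the computation behind \eqref{evi} is redone in
Step~2 below.

\subsection{Proof of Theorem~\ref{thmmain}(i)}\

\medskip\noindent{\bf Step 1:} \emph{Reduction to regular solutions.}

By approximation in $L^1(\mu)$ with convergence of the initial entropy, and by lower
semicontinuity, we may assume that $f_0=h_0\mu$ with $h_0$ smooth, positive, and
constant outside a compact set.

We may also assume that $\nabla^2V$ is bounded. Indeed, let $\nu_\eps=e^{-V_\eps}dx$
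be the convolution of $\nu$ with the centered Gaussian of covariance $\eps I$, where
$K\eps<1$. It satisfies $\mathrm{LSI}(\lambda/(1+\lambda\eps))$. Moreover
$\nabla^2V_\eps(x)=\eps^{-1}I-\eps^{-2}\Cov(\pi_x)$, where $\pi_x(dy)$ is
proportional to $e^{-V(y)-|x-y|^2/(2\eps)}dy$. So the Brascamp--Lieb inequality gives
\[
-\frac K{1-K\eps}\,I\le\nabla^2V_\eps\le\frac1\eps\,I .
\]
As $\eps\to0$, we have $\nu_\eps\to\nu$ in $L^1$ and $\nabla V_\eps\to\nabla V$
locally uniformly. For a given starting point and Brownian path the trajectories
converge, because the limiting one does not explode. Hence the solutions issued from
the normalization of $h_0\,(\nu_\eps\otimes M)$ converge weakly to $f_t$. Their
initial entropies converge too, and \eqref{main} passes to the limit.

Now the stochastic flow is Lipschitz. Thus $h_t=P_t^*h_0$ stays between two positive
constants, and $|\nabla h_t|\le Ce^{Ct}$. It is smooth for $t>0$ by H\"ormander's
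theorem. These bounds justify the usual entropy identity, and the Gaussian
logarithmic Sobolev inequality gives
\begin{equation}\label{diss}
-H'=\gamma\int\frac{|\nabla_vh_t|^2}{h_t}\,d\mu\ge2\gamma H_v .
\end{equation}
On bounded time intervals, the functions $\log(\rho e^V)$, $m$, $\Sigma$ and their
first $x$-derivatives are continuous and bounded. The moment equations read
\begin{equation}\label{moments}
\partial_t\rho+\nabla\cdot(\rho m)=0,\qquad
\alpha:=\partial_tm+m\cdot\nabla m=-\gamma m-\nabla V-\frac{\nabla\cdot(\rho\Sigma)}\rho .
\end{equation}
In particular $m$ is $C^1$ and $|\alpha|\le C(1+|x|)$. The flow $\Phi_{t,s}$ of $m$
sends $\rho_t$ to $\rho_s$, and $\partial_s^2\Phi_{t,s}=\alpha(s,\Phi_{t,s})$.

\medskip\noindent{\bf Step 2:} \emph{Second derivative of the regularized entropy.}

Fix $\tau>0$ with $(\lambda+K)\tau\le1/4$, and define
\[
F(t)=\min_\sigma\Bigl\{\tfrac12W_2^2(\rho_t,\sigma)+\tau H_\nu(\sigma)\Bigr\}.
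\]
The minimum is attained since the sublevel sets of $H_\nu$ are weakly compact. Fix
$t$, let $\sigma$ be a minimizer, and write $\rho=\rho_t$, $W=W_2(\rho,\sigma)$.
Comparison of $\sigma$ with $\rho$ gives
\begin{equation}\label{compare}
H_\nu(\sigma)+\frac{W^2}{2\tau}\le H_x .
\end{equation}
By the theorems of Brenier and McCann \cite[Theorems~2.12 and~4.8]{Vtopics}, the
optimal map from $\rho$ to $\sigma$ is the gradient of a convex function $\psi$,
whose Alexandrov Hessian satisfies
\begin{equation}\label{MA}
\rho=\sigma(\nabla\psi)\,\det\nabla^2\psi\qquad\text{almost everywhere.}
\end{equation}
Since $\rho>0$, the function $\psi$ is finite on $\R^n$. Set $\xi(x)=x-\nabla\psi(x)$.

The $C^2$ function
\[
G(s)=\frac12\int|\Phi_{t,s}-\nabla\psi|^2\rho+\tau H_\nu(\sigma)
\]
lies above $F$ and touches it at $s=t$. By Step~1 and \eqref{compare}, its first two
derivatives are bounded uniformly for $s,t$ in a bounded interval. So $F$ is
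Lipschitz and semiconcave on bounded intervals, and for almost every $t$,
\begin{equation}\label{F12}
F'=\int\xi\cdot m\,\rho,\qquad F''\le\int\bigl(|m|^2+\xi\cdot\alpha\bigr)\rho .
\end{equation}

Let $\chi_R=\chi(\cdot/R)$ be a standard nonnegative cutoff. The singular part of the
distributional Hessian of $\psi$ is nonnegative, and so is $\Sigma$. Therefore
\[
-\int\chi_R\,\xi\cdot\bigl(\nabla\cdot(\rho\Sigma)\bigr)
\le\int\chi_R\,\tr\bigl(\Sigma(I-\nabla^2\psi)\bigr)\rho+O(1/R).
\]
Next, $\tr(\Sigma\nabla^2\psi)\ge n+\log\det\Sigma+\log\det\nabla^2\psi$, and by
semiconvexity $-\xi\cdot\nabla V\le V(\nabla\psi)-V+K|\xi|^2/2$. Together with
\eqref{MA} this yields, almost everywhere,
\begin{multline*}
\tr\bigl(\Sigma(I-\nabla^2\psi)\bigr)-\xi\cdot\nabla V
\le\bigl(\tr\Sigma-n-\log\det\Sigma\bigr)\\
+\log(\sigma e^V)(\nabla\psi)-\log(\rho e^V)+\frac K2|\xi|^2 .
\end{multline*}
Each term on the right is $\rho$-integrable. Letting $R\to\infty$ and using
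\eqref{gauss}, \eqref{moments} and \eqref{F12}, we obtain
\begin{equation}\label{Fsecond}
F''+\gamma F'\le2H_v-H_x+H_\nu(\sigma)+\frac K2W^2,\qquad|F'|\le W\sqrt{2H_v}.
\end{equation}

\medskip\noindent{\bf Step 3:} \emph{Use of the logarithmic Sobolev inequality.}

Let $\zeta$ be a smooth compactly supported vector field. Compare $\sigma$ with its
image by $x\mapsto x+\eps\zeta(x)$, and let $\eps\to0^\pm$. This gives
\[
\tau\left|\int(\nabla V\cdot\zeta-\nabla\cdot\zeta)\,d\sigma\right|
\le W\,\|\zeta\|_{L^2(\sigma)},
\]
which means that $I_\nu(\sigma)\le W^2/\tau^2$. Hence
$H_\nu(\sigma)\le W^2/(2\lambda\tau^2)$. With $\delta=\lambda\tau/2$, apply
\eqref{compare} to $(1-\delta)H_x$:
\begin{align*}
H_x-H_\nu(\sigma)-\frac K2W^2
&\ge\delta H_x-\delta H_\nu(\sigma)+(1-\delta-K\tau)\frac{W^2}{2\tau}\\
&\ge\delta H_x+\Bigl(\frac12-\delta-K\tau\Bigr)\frac{W^2}{2\tau}
\ge\delta H_x+\frac{W^2}{8\tau}.
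\end{align*}
Since $\delta\le1/8$, it follows from \eqref{Fsecond} that
\begin{equation}\label{key}
F''+\gamma F'\le\frac{17}8H_v-\frac{\lambda\tau}2H-\frac{W^2}{8\tau}.
\end{equation}

\medskip\noindent{\bf Step 4:} \emph{Conclusion.}

Let $\Theta=\sqrt{\gamma^2+\lambda+K}$ and first assume $t\le2\pi/\Theta$. Choose
$\tau=(t/4\pi)^2$, which is admissible, and let $w(s)=\sin^2(\pi s/t)$. Then
$|w'-\gamma w|\le(2\pi/t+\gamma)\sqrt w\le\sqrt{w/\tau}$, so
\[
|(w'-\gamma w)F'|\le\frac{wW^2}{8\tau}+4H_v .
\]
Combining this with \eqref{key}, we find that almost everywhere on $(0,t)$,
\[
(wF')'\le\frac{49}8H_v-\frac{\lambda\tau}2\,wH .
\]
The function $wF'$ vanishes at both ends, and the singular part of its derivative is
nonpositive. So the left-hand side has a nonnegative integral. By \eqref{diss} and
the monotonicity of $H$,
\[
\frac{\lambda\tau t}4\,H(t)\le\frac{49}{16\gamma}\bigl(H(0)-H(t)\bigr).
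\]
Thus $H(t)\le H(0)/(1+r)$, where $r=\gamma\lambda t^3/(196\pi^2)\le1/7$. As
$\log(1+r)\ge7r/8$,
\[
H(t)\le\exp\Bigl(-\frac{\gamma\lambda t^3}{224\pi^2}\Bigr)H(0).
\]
The same argument applies on any time interval of length at most $2\pi/\Theta$. For
general $t$, divide $[0,t]$ into $\lceil\Theta t/2\pi\rceil$ equal intervals. Their
length is at least $2\pi/(\Theta+2\pi/t)$, and \eqref{main} follows. Finally, if
$t=50\,\Theta^2/(\gamma\lambda)$, then $t\ge50/\Theta$ and the factor in \eqref{main}
is less than $1/2$. \qed

\subsection{Proof of Theorem~\ref{thmmain}(ii)}

Take $f_0=\rho_0\otimes M$, where $\rho_0=u^2\nu$ with $u\in C_c^\infty$. Let
$I=I_\nu(\rho_0)$ and $\ell(t)=\int_0^t\sqrt{2H_v}$. By the continuity equation and
\eqref{gauss}, $W_2(\rho_0,\rho_t)\le\ell(t)$. The HWI inequality
\cite[Corollary~20.13]{Vold} states that
\[
H_\nu(\rho_0)-H_\nu(\rho_t)\le\sqrt I\,W_2(\rho_0,\rho_t)+\frac K2W_2^2(\rho_0,\rho_t).
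\]
Since $H(t)\le H(0)=H_\nu(\rho_0)$, this gives
\[
\frac12\ell'(t)^2=H(t)-H_x(t)\le H(0)-H_x(t)\le\sqrt I\,\ell(t)+\frac K2\ell(t)^2 .
\]
So $\ell$ lies below the maximal solution of the corresponding differential equation,
which is $\sqrt I\,(\cosh(\sqrt Kt)-1)/K$. Substituting this bound, we get
\[
H(0)-H(t)\le H(0)-H_x(t)\le\frac{\sinh^2(\sqrt Kt)}{2K}\,I .
\]
For $t>T$ the left-hand side is at least $H_\nu(\rho_0)/2$. This proves the
inequality for $u\in C_c^\infty$, and the general case follows by density. \qed

\part{The energy criterion}\label{partII}

A potential which grows like $|x|^4$ need not be semiconvex. In this part we give a
necessary and sufficient condition for hypocoercivity in entropy which applies to
such potentials. The constants are no longer dimension-free.

\section{Main theorem}

Our only assumption is
\begin{equation}\label{growth}
\int e^{-V/2}\,dx<\infty,\qquad\log(1+|\nabla V|)\le C(1+|V|).
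\end{equation}

\begin{Thm}\label{thmenergy}
Under \eqref{growth}, the following statements are equivalent:

(i) the equation is hypocoercive in entropy;

(ii) there are $T>0$, $\theta\in(0,1)$ and $C$ such that $P_TE\le\theta E+C$.

\noindent If they hold, then there are $C,c>0$ such that for every probability
measure $f_0$,
\begin{equation}\label{measure}
H_\mu(f_t)\le Ce^{-ct}\int E\,df_0\qquad(t\ge1).
\end{equation}
\end{Thm}

\begin{Cor}\label{corfield}
Assume \eqref{growth}, and let $b$ be a $C^1$ vector field on $\R^n$ such that, for
some $C,c>0$ and all $x,v$,
\[
|b|^2\le C(1+|V|),\qquad v\cdot(\nabla b)v\le C|v|^2,\qquad b\cdot\nabla V\ge cV-C .
\]
Then the equation is hypocoercive in entropy for every $\gamma>0$.
\end{Cor}

\begin{Ex}
The choice $b(x)=x$ works whenever, for some $p\ge2$ and all large $|x|$,
\[
c|x|^p\le x\cdot\nabla V\le C|x|^p,\qquad|\nabla V|\le e^{C|x|^p}.
\]
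This answers the question about power-like potentials in \cite[Section~9]{V} with no
condition on $\nabla^2V$. If instead \eqref{growth} holds, and $|\nabla V|^2\ge cV$
and $V\|\nabla^2V\|\le C|\nabla V|^2$ outside a compact set, one can take
$b=V\nabla V/|\nabla V|^2$ near infinity. This covers the potentials of
\cite[Corollary~3]{CGMZ}, though without the explicit constants of that paper.
\end{Ex}

\begin{Rk}
A logarithmic Sobolev inequality implies the first half of \eqref{growth}, by the
Gaussian tails of $\nu$ and the Cauchy--Schwarz inequality. A bounded Hessian implies
the second half. So Theorem~\ref{thmmain} and \eqref{measure} contain the convergence
statement of \cite[Theorem~39]{V}, including measure initial data.
\end{Rk}

The proof of Theorem~\ref{thmenergy} starts from a crude regularization estimate. Its
point is that the size of the force enters only through a logarithm.

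\begin{Lem}\label{lemreg}
Under \eqref{growth}, $H_\mu(f_1)\le C\int E\,df_0$ for every $f_0$.
\end{Lem}

\begin{proof}
By convexity we may take $f_0=\delta_z$. It\^o's formula gives
\[
\sqrt{E(Z_s)}\le\sqrt{E(z)}+\frac{\gamma ns}2+N_s,
\]
where $N$ is a continuous martingale with $N_0=0$ and
$\langle N\rangle_s\le\gamma s$. In particular
$\EE\,e^{aN_s^2}\le(1-2a\gamma s)^{-1/2}$ if $0\le2a\gamma s<1$. By \eqref{growth}
there are $t_0\in(0,1]$ and $C_0>0$, independent of $z$, such that
\[
\EE\,|\nabla V(X_s)|^2\le e^{C_0E(z)}\qquad(s\le t_0).
\]
Set $t=t_0e^{-C_0E(z)}$, and let $g_t$ be the law at time $t$ of the process started at
$z$ with the force $\nabla V$ removed. By Girsanov's theorem,
\[
H_{g_t}(f_t)\le\frac1{4\gamma}\int_0^t\EE\,|\nabla V(X_s)|^2ds\le\frac1{4\gamma}.
\]
The Gaussian density $g_t$ is bounded by $Ct^{-2n}$. Therefore
\[
H_\mu(f_1)\le H_\mu(f_t)\le H_{g_t}(f_t)+2n\log(1/t)+P_tE(z)+C\le C'E(z).\qedhere
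\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmenergy}]
By \eqref{legendre} with $u=E/2$,
\begin{equation}\label{EH}
\int E\,df\le2H_\mu(f)+C .
\end{equation}
If (i) holds, Lemma~\ref{lemreg} gives \eqref{measure}. Then \eqref{EH} gives
$P_tE\le Ce^{-ct}E+C$ for $t\ge1$, and (ii) follows.

Now assume (ii). By iteration, $P_{kT}E\le\theta^kE+C$. Lemma~\ref{lemreg} and
\eqref{EH} give $H_\mu(f_{kT+1})\le C\theta^kH_\mu(f_0)+C$. So there are $t_1$ and
$C_1$ such that
\begin{equation}\label{defective}
H_\mu(fP_{t_1})\le\frac14H_\mu(f)+C_1\qquad\text{for all }f.
\end{equation}
Lemma~\ref{lemtight} in the Appendix removes the constant $C_1$, provided that
\begin{equation}\label{L2}
\|P_t\|_{L^2_0\to L^2_0}\longrightarrow0\qquad(t\to\infty),
\end{equation}
where $L^2_0$ is the space of functions of mean zero in $L^2(\mu)$. It remains to
prove \eqref{L2}.

The sublevel sets of $E$ are compact. Indeed, by \eqref{growth}, if $V(x)\le r$ then
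$V\le r+1$ on a ball of radius $c(r)>0$ around $x$, and $e^{-V}$ is integrable. The
transition density is smooth by H\"ormander's theorem, and by controllability every
nonempty open set has positive probability at every positive time. So the measures
$P_T(z,\cdot)$, for $z$ in a compact set, dominate a common nonzero measure
\cite[Sections~2 and~3]{MSH}. This property and (ii) are the hypotheses of Harris'
theorem~\cite{HM}. It provides $C$ and $r<1$ such that, if $\int u\,d\mu=0$,
\[
\sup\frac{|P_{kT}u|}E\le Cr^k\sup\frac{|u|}E .
\]
As $E$ is even in $v$, the same bound holds for $P_{kT}^*$.

We now apply to $S=P_{kT}^*P_{kT}$ an argument which is classical for reversible
chains~\cite{RR}. Let $u\in L^2_0$ be bounded, with $\|u\|_{L^2}=1$. By the spectral
theorem and Jensen's inequality,
\[
\|P_{kT}u\|_{L^2}^{2j}\le\langle S^ju,u\rangle\le(Cr^k)^{2j}\,\|u\|_\infty^2\int E\,d\mu .
\]
Letting $j\to\infty$ gives $\|P_{kT}u\|_{L^2}\le Cr^k$, and \eqref{L2} follows.
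\end{proof}

\begin{proof}[Proof of Corollary~\ref{corfield}]
We use a Lyapunov function of the usual type~\cite{Wu,MSH}. For small $\eps>0$, the
function $G=E+\eps\,b\cdot v$ lies between $E/2$ and $2E$, and
\begin{align*}
\cL G&=\gamma(n-|v|^2)+\eps\bigl(v\cdot(\nabla b)v-b\cdot\nabla V-\gamma\,b\cdot v\bigr)\\
&\le C-\frac\gamma4|v|^2-\eps cV+\frac{\eps^2\gamma}2|b|^2\le C'-c'G .
\end{align*}
Hence $P_tE\le4e^{-c't}E+C''$, and Theorem~\ref{thmenergy} applies.
\end{proof}

\part{Optimality and counterexamples}\label{partIII}

At large scales the noise is negligible, and the process follows the equation
$\ddot x+\gamma\dot x+\nabla V(x)=0$. The logarithmic Sobolev inequality then amounts
to the Polyak--\L ojasiewicz inequality $|\nabla V|^2\ge2\lambda(V-\inf V)$, as shown
by Chewi and Stromme~\cite{CS}. (For rates of convergence of this equation under that
inequality see~\cite{AGV}, and for lower bounds for discrete algorithms see~\cite{YFL}.
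These results are not used below.)

That inequality makes the force large, but energy is lost only at the rate
$\gamma|\dot x|^2$. A large force can be spent entirely on keeping a slow particle on a
very small circle. We shall build potentials in which this goes on for a long time.

\section{Main results}

\begin{Thm}[optimality of the rate]\label{thmopt}
There is a numerical constant $c>0$ such that for all $\gamma>0$, $\lambda>0$ and
$K\ge0$,
\[
c\,\frac{\gamma^2+\lambda+K}{\gamma\lambda}\le\sup T_\gamma(V)
\le50\,\frac{\gamma^2+\lambda+K}{\gamma\lambda}.
\]
The supremum is over all dimensions and all $V$ such that $\nabla^2V\ge-KI$ and $\nu$
satisfies $\mathrm{LSI}(\lambda)$.
\end{Thm}

\begin{Thm}[slowly growing Hessians]\label{thmcounter}
Let $n\ge3$, $\gamma>0$, and let $\kappa:\R_+\to[1,\infty)$ tend to infinity at
infinity. There is $V\in C^\infty(\R^n)$ such that

(a) $|x|^2/4\le V\le|x|^2$, and $\nu$ satisfies a logarithmic Sobolev inequality;

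(b) $\|\nabla^2V(x)\|\le\min(\kappa(|x|),1+2|\nabla V(x)|)$, and $\nabla^jV$ is bounded
for each $j\ge3$;

(c) for some $f_0$ with finite entropy and finite moments of all orders,
\[
\limsup_{t\to\infty}\frac1t\log\|f_t-\mu\|_{\mathrm{TV}}=0 .
\]
By Pinsker's inequality, $H_\mu(f_t)$ does not decay exponentially.
\end{Thm}

\begin{Rk}
This example satisfies every hypothesis of \cite[Theorem~39]{V} except the boundedness
of $\nabla^2V$. It also satisfies those of \cite[Theorem~35]{V}. So hypocoercivity in
$L^2$ and a logarithmic Sobolev inequality do not together imply hypocoercivity in
entropy.
\end{Rk}

\begin{Thm}[unrestricted Hessians]\label{thmHN}
For every $n\ge1$ there is $V\in C^\infty(\R^n)$, $V\ge|x|^2/2$, such that $\nu$
satisfies a logarithmic Sobolev inequality and $-\Delta+\nabla V\cdot\nabla$ has compact
resolvent in $L^2(\nu)$, while for every $\gamma>0$ the operator $L$ does not have
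compact resolvent, $\|P_t\|_{L^2_0\to L^2_0}=1$ for all $t$, and $T_\gamma(V)=\infty$.
\end{Thm}

\begin{Rk}
Helffer and Nier \cite[Conjecture~1.2]{HN} conjectured that $L$ has compact resolvent
if and only if the Witten Laplacian, which is unitarily equivalent to
$-\Delta+\nabla V\cdot\nabla$, does. See~\cite{Li} for positive results under
conditions on the Hessian. Theorem~\ref{thmHN} disproves the conjecture for general
smooth potentials. It says nothing about polynomial ones.
\end{Rk}

\section{A slow spiral}\label{secspiral}

\subsection{The curve}

Fix $\omega\ge10(1+\gamma)$, $N\ge1$ and $n\ge2N+1$. Write
$\R^n=\R^{n-2N}\times\mathbb C^N$. Let $\Omega$ be the antisymmetric map which vanishes
on the first factor and multiplies the $j$-th complex coordinate by $i\omega_j$, where
$\omega_j=\omega(1+j/N)$. Let $x_0$ be a unit vector whose complex coordinates all
equal $\omega^{-2}N^{-1/2}$. Then
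\[
\beta:=|\Omega x_0|\in[1/\omega,2/\omega],\qquad|\Omega^2x_0|\in[1,4].
\]
By the intermediate value theorem there is $a\in(0,2\gamma\beta^2)$ such that
\begin{equation}\label{defa}
(\gamma-a)(a^2+\beta^2)=a .
\end{equation}
It satisfies
\begin{equation}\label{sizea}
\frac\gamma{2\omega^2}\le a\le\frac{8\gamma}{\omega^2}\le\min\Bigl(\frac\gamma2,\frac1\omega\Bigr).
\end{equation}
Set
\[
S=\Omega-aI,\qquad Q=-(S^2+\gamma S),\qquad\Gamma(t)=e^{tS}x_0,\qquad q(t)=(Q-I)\Gamma(t).
\]
The maps $e^{tS}$ are similarities of ratio $e^{-at}$. The curve solves
\begin{equation}\label{ode}
\Gamma''+\gamma\Gamma'=-Q\Gamma=-(\Gamma+q),
\end{equation}
so we want to perturb $|x|^2/2$ by a function with gradient $q$ along the curve. This is
possible because
\begin{equation}\label{orth}
q\cdot\Gamma'=0 .
\end{equation}
Indeed, $(S^2+\gamma S+I)x_0\cdot Sx_0=(\gamma-a)|Sx_0|^2-a$, which vanishes by
\eqref{defa}.

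From $Q=a(\gamma-a)I-\Omega^2+(2a-\gamma)\Omega$ we see that $Qx_0\cdot x_0\ge0$ and
$1\le|Qx_0|\le5$. Since $\Gamma+\theta q=(1-\theta)\Gamma+\theta Q\Gamma$, it follows that
\begin{equation}\label{segment}
\frac{|\Gamma|}{\sqrt2}\le|\Gamma+\theta q|\le5|\Gamma|\qquad(0\le\theta\le1).
\end{equation}
Since $\|S\|\le3\omega$, we also have
\begin{equation}\label{derivs}
|\Gamma'(0)|\ge\frac1\omega,\qquad|\Gamma^{(k)}(0)|\le3^k\omega^{k-2}\ \ (k\ge1),
\qquad|q^{(k)}(0)|\le6(3\omega)^k\ \ (k\ge0).
\end{equation}

\begin{Lem}\label{lemsep}
There is $\delta\in(0,1)$ such that
$|\Gamma(t)-x_0|\ge\delta\omega^{-2}\min(\omega|t|,1)$ for all $t\in\R$. If $N$ is large
enough, depending on $\gamma$ and $\omega$, then $\delta$ is a numerical constant.
\end{Lem}

\begin{proof}
We have
\[
|\Gamma(t)-x_0|^2=(1-e^{-at})^2+\frac{2e^{-at}}{\omega^4}\cdot\frac1N\sum_{j=1}^N(1-\cos\omega_jt).
\]
The first term proves the first claim. By \eqref{sizea} it also proves the second one
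for $|t|\ge2\omega^2/\gamma$. For smaller $|t|$ we have $e^{-at}\ge e^{-16}$. If
$\omega|t|\le1$, each summand is at least $\omega^2t^2/4$. On the compact set
$1/\omega\le|t|\le2\omega^2/\gamma$, the average converges uniformly as $N\to\infty$ to
$\int_1^2(1-\cos\omega tu)\,du$, which is bounded below by a positive numerical constant.
\end{proof}

\subsection{The potential}

In this subsection the constants $C$ and $\eta$ depend only on $\delta$.

Let $|x-x_0|<\eta\omega^{-2}$, with $\eta$ small. By Lemma~\ref{lemsep}, any point
$\Gamma(s)$ nearest to $x$ has $\omega|s|\le2\eta/\delta$. On that interval the second
derivative of $s\mapsto|x-\Gamma(s)|^2/2$ is at least $\omega^{-2}/2$, by \eqref{derivs}.
So $s=s(x)$ is unique and smooth. With $y(x)=x-\Gamma(s(x))$, implicit differentiation
and \eqref{derivs} give
\begin{equation}\label{proj}
\nabla s=\frac{\Gamma'}{|\Gamma'|^2-y\cdot\Gamma''},\qquad
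|\nabla s|\le C\omega,\quad\|\nabla y\|\le C,\quad\|\nabla^2s\|\le C\omega^3 .
\end{equation}
Let $d(x)$ be the distance from $x$ to the curve. The similarities $e^{tS}$ preserve the
curve, so $s$ and $y$ are defined and smooth on the whole tube
$\{\omega^2d<\eta|x|/2\}$. There $|y|=d$, $\nabla(d^2/2)=y$ and $y\cdot\Gamma'(s)=0$.

Given $\Lambda\ge0$, define on the tube
\[
G=q(s)\cdot y+\frac\Lambda2d^2 .
\]
By \eqref{orth}, \eqref{derivs}, \eqref{proj} and similarity,
\begin{equation}\label{gradG}
\nabla G=q(s)+(q'(s)\cdot y)\nabla s+\Lambda y,\qquad|q'(s)|\,|\nabla s|\le C\omega^2 .
\end{equation}
For $0<\eps<\eta/2$, choose a smooth $\chi:\R_+\to[0,1]$, equal to $1$ near $0$ and to
$0$ on $[\eps,\infty)$, such that $|r\chi'(r)|\le\eps$. This is possible because
$\int_0dr/r$ diverges. Define, on $\R^n\setminus\{0\}$,
\[
D(x)=\chi\bigl(\omega^2d(x)/|x|\bigr)\,G(x),
\]
extended by zero outside the tube. This function is smooth and satisfies
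$D(e^{tS}x)=e^{-2at}D(x)$. Hence $|x|^{j-2}|\nabla^jD|$ is bounded for each $j$.

\begin{Lem}\label{lempot}
Let $\eps$ be small enough, depending only on $\delta$ and $\Lambda$. Let
$\zeta:\R^n\to[0,1]$ be smooth, vanish near $0$, and satisfy $|\nabla\zeta|\le10/|x|$.
Then $V=|x|^2/2+\zeta D$ satisfies
\begin{equation}\label{Vbounds}
\frac{|x|^2}4\le V\le|x|^2,\qquad\frac{|x|}2\le|\nabla V|\le6|x| .
\end{equation}
If $\Lambda=0$, then $\|\nabla^jD\|\le C\omega^{2j-2}|x|^{2-j}$ for $j=0,1,2$.
\end{Lem}

\begin{proof}
On the support of $D$ we have $d\le\eps\omega^{-2}|x|$ and $|G|\le C(1+\Lambda)|x|d$.
The gradient of $\chi(\omega^2d/|x|)$ is at most $\eps(1/d+1/|x|)$. By \eqref{gradG},
\[
\nabla V=\Gamma(s)+\zeta\chi\,q(s)+O\bigl((1+\Lambda)\eps|x|\bigr).
\]
So \eqref{Vbounds} follows from \eqref{segment} and the bound on $G$.

By similarity it suffices to prove the last claim for $|x-x_0|<\eta\omega^{-2}$. There
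\eqref{derivs}, \eqref{proj} and \eqref{gradG} give $\|\nabla^jG\|\le C\omega^{2j-2}$ for
$j\le2$. The cutoff is a smooth function of $\omega^4|y|^2/|x|^2$, fixed in terms of
$\delta$, so its derivatives of order $j\le2$ are at most $C\omega^{2j}$. Leibniz's rule
concludes the proof.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{thmopt}}

The upper bound is in Theorem~\ref{thmmain}. Replacing $V(x)$ by $V(rx)$ and $\gamma$
by $r\gamma$ changes $(\lambda,K,T_\gamma)$ into $(r^2\lambda,r^2K,T_\gamma/r)$. So we
may assume that $\lambda$ is the numerical constant $\lambda_0$ of Lemma~\ref{lemlsi}
in the Appendix.

First take $V=\lambda x^2/2$ on $\R$. The translate of $\mu$ by $(x(t),\dot x(t))$ is a
solution if $\ddot x+\gamma\dot x+\lambda x=0$. Its entropy is
$H=(\lambda x^2+\dot x^2)/2$, so $H'\ge-2\gamma H$. If $\dot x(0)=0$, then
$|x(t)|\le|x(0)|$ and hence $|\dot x|\le\lambda|x(0)|/\gamma$. These two facts give
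\[
T_\gamma(V)\ge\max\Bigl(\frac{\log2}{2\gamma},\,\frac\gamma{4\lambda}\Bigr).
\]
This proves the lower bound when $K$ is at most a numerical multiple of $(1+\gamma)^2$.

For larger $K$, use Section~\ref{secspiral} with $\Lambda=0$ and $N$ large. Fix a radial
cutoff $\zeta$ as in Lemma~\ref{lempot}, equal to $1$ for $1/2\le|x|\le2$ and supported
in $1/4\le|x|\le4$. Then $V_1=|x|^2/2+\zeta D$ satisfies $\|\nabla^2V_1\|\le C_*\omega^2$
with a numerical constant $C_*$. Choose $\omega=\sqrt{K/C_*}$; this is allowed when
$K\ge100\,C_*(1+\gamma)^2$. The potential $V_R(x)=R^2V_1(x/R)$ satisfies \eqref{Vbounds}
and $\|\nabla^2V_R\|\le K$, and it equals $|x|^2/2$ for $|x|\le R/4$. For large $R$,
Lemma~\ref{lemlsi} gives $\mathrm{LSI}(\lambda_0)$.

Let $f_0$ be the standard Gaussian centered at $R(\Gamma(0),\Gamma'(0))$, and let
$e_0=(1+|\Gamma'(0)|^2)/2$. Since $D$ vanishes on the curve, $H_\mu(f_0)/R^2\to e_0$ as
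$R\to\infty$. The process $Z/R$ solves the stochastic equation with potential $V_1$ and
with the noise divided by $R$. Take $t=1/(4a)$. By \eqref{ode} and \eqref{gradG},
$\Gamma$ solves the noiseless equation on $[0,t]$, so $Z_t/R\to(\Gamma(t),\Gamma'(t))$ in
probability. Apply \eqref{legendre} with $u=\frac9{10}(V_R+|v|^2/2)$. By \eqref{Vbounds},
$\int e^ud\mu$ is bounded uniformly in $R$. Fatou's lemma yields
\[
\liminf_{R\to\infty}\frac{H_\mu(f_t)}{R^2}\ge\frac9{10}\,e^{-1/2}e_0>\frac{e_0}2 .
\]
So for large $R$ we have $T_\gamma(V_R)\ge1/(4a)\ge K/(32\,C_*\gamma)$, by
\eqref{sizea}. \qed

\subsection{Proof of Theorem~\ref{thmcounter}}\

\medskip\noindent{\bf Step 1:} \emph{Stability of the spiral.}

Take $N=1$ and fix $\omega$. Suppose that $V=|x|^2/2+D$ on the shell
$R/2\le|x|\le2R^2$. Start the process at the point $z=(\Gamma(t_0),\Gamma'(t_0))$ with
$|\Gamma(t_0)|=R^2$, and let $T=(\log R)/a$. We claim that if $\Lambda$, and then $R$,
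are large enough, then
\begin{equation}\label{trap}
\mathbb P\bigl(|X_T|>R/2\bigr)\ge\frac12 .
\end{equation}

Let $\eps'>0$ be such that $\chi=1$ on $[0,2\eps']$, and let
\[
\mathcal O=\{\omega^2d<\eps'|x|,\ R/2<|x|<2R^2\}.
\]
On $\mathcal O$, formula \eqref{gradG} gives
\[
\nabla V=Qx+\Lambda y+r,\qquad r=(I-Q)y+(q'(s)\cdot y)\nabla s .
\]
Here $|r|\le C_1d$, with $C_1$ independent of $\Lambda$ and $R$. Set
\[
w=v-Sx,\qquad J=\frac{|w|^2}2+\frac\Lambda2d^2 .
\]
The drift of $w$ is $-(\gamma I+S)w-\Lambda y-r$. Moreover
$y\cdot Sx=y\cdot\Gamma'(s)+y\cdot Sy=-ad^2$. Therefore
\[
\cL J=\gamma n-(\gamma-a)|w|^2-r\cdot w-a\Lambda d^2\le\gamma n,
\]
once we choose $\Lambda=1+C_1^2/(4a(\gamma-a))$.

Let $T'$ be the minimum of $T$ and the exit time of $X$ from $\mathcal O$. Since
$J(z)=0$, the maximal inequality shows that, with probability at least $1/2$, we have
$J\le2\gamma nT$ on $[0,T']$. On this event $|w|$ and $d$ are at most
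$2\sqrt{\gamma nT}$. Since $\dot X=SX+w$,
\[
|X_t-\Gamma(t_0+t)|\le\frac{2\sqrt{\gamma nT}}a=O\bigl(\sqrt{\log R}\bigr)\qquad(t\le T').
\]
But $|\Gamma(t_0+t)|\in[R,R^2]$ for $0\le t\le T$. So for large $R$ the point $X_{T'}$
lies in the open set $\mathcal O$. This forces $T'=T$ and proves \eqref{trap}.

\medskip\noindent{\bf Step 2:} \emph{Gluing.}

For each $k\ge1$ choose $\omega_k$ so large that $a_k\le k^{-2}$. Choose $\Lambda_k$ as
in Step~1, and let $D_k$ be the corresponding function in Lemma~\ref{lempot}. Given
$R_k\ge2$ with $R_{k+1}>16R_k^2$, let $\zeta_k$ be a cutoff as in that lemma, equal to
$1$ for $R_k/2\le|x|\le2R_k^2$ and supported in $R_k/4\le|x|\le4R_k^2$. We can arrange
that $|\nabla^j\zeta_k|\le C_j|x|^{-j}$ with $C_j$ independent of $R_k$. Define
\[
V=\frac{|x|^2}2+\sum_k\zeta_kD_k .
\]
The supports are disjoint, so \eqref{Vbounds} holds. We have
$|\nabla^j(\zeta_kD_k)|\le C_{j,k}|x|^{2-j}$, where $C_{j,k}$ does not depend on $R_k$.
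We can therefore choose the $R_k$ successively so large that \eqref{trap} holds and that,
on the $k$-th shell,
\[
\|\nabla^2V\|\le\min(\kappa(|x|),|x|),\qquad\Delta V\le\frac{|x|^2}{16},
\qquad|\nabla^jV|\le1\quad(3\le j\le k).
\]
This proves (b). If $R_1$ is large, Lemma~\ref{lemlsi} gives (a). Since \eqref{Vbounds}
gives a Gaussian tail bound for $\nu$ which is independent of all these choices, we can
also require that $\nu(|x|>R_k/2)\le R_k^{-k}/4$.

\medskip\noindent{\bf Step 3:} \emph{The initial datum.}

Let $z_k$ and $T_k=(\log R_k)/a_k$ be as in Step~1. Let $f_0=\sum p_k\delta_{z_k}$, with
$p_k$ proportional to $R_k^{-k}$; note that $p_k\ge R_k^{-k}$. Since $|z_k|\le2R_k^2$,
all moments of $f_0$ are finite. By \eqref{trap},
\[
(f_{T_k}-\mu)\bigl(|x|>R_k/2\bigr)\ge\frac14R_k^{-k}=\frac14e^{-ka_kT_k}\ge\frac14e^{-T_k/k},
\]
and $T_k\to\infty$. Finally replace $f_0$ by $f_1$. It has finite entropy by
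Lemma~\ref{lemreg}, and finite moments because $\nabla V$ grows linearly. This proves
(c). \qed

\subsection{Proof of Theorem~\ref{thmHN}}

The example uses thin high barriers, the familiar device which separates Poincar\'e's
inequality from Cheeger's. It suffices to treat $n=1$, and to add $|x'|^2/2$ in the
remaining variables. Let $b:\R\to[0,1]$ be smooth and supported in $[-1,1]$, with
$b(0)=1$, and set
\[
V(x)=\frac{x^2}2+\sum_{k\ge1}k^3\,b\bigl(e^{2k^3}(x-k)\bigr).
\]
By the criterion of Bobkov and G\"otze~\cite{BG}, $\nu$ satisfies a logarithmic Sobolev
inequality if and only if
\[
\nu[x,\infty)\,\log\frac1{\nu[x,\infty)}\,\int_0^xe^V
\]
stays bounded as $x\to+\infty$, and the symmetric condition holds at $-\infty$. Only the
first condition needs checking. The $k$-th barrier contributes at most $Ce^{k^2/2-k^3}$
to the integral. So for large $x$ we have $\int_0^xe^V\le Ce^{x^2/2}/x$ and
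$\nu[x,\infty)\le Ce^{-x^2/2}/x$, and the condition holds. The logarithmic Sobolev
inequality makes $u^2$ uniformly integrable on bounded sets of $H^1(\nu)$. With Rellich's
theorem, this shows that $H^1(\nu)$ is compactly embedded in $L^2(\nu)$. So
$-\Delta+\nabla V\cdot\nabla$ has compact resolvent.

Now consider the stationary process. For Lipschitz $g$,
\[
\EE\,|g(X_t)-g(X_0)|\le\int_0^t\EE\,|g'(X_s)U_s|\,ds\le t\int|g'|\,d\nu .
\]
Let $g$ tend to $1_{x>k}$, and set $u_k=1_{x>k}/\sqrt{\nu(x>k)}$. Since
$\nu(x>k)\ge ce^{-(k+1)^2/2}$,
\[
\|P_tu_k-u_k\|_{L^2(\mu)}^2\le\frac{Ct\,e^{-V(k)}}{\nu(x>k)}\le C't\,e^{k-k^3}.
\]
The $u_k$ are unit vectors which tend weakly to $0$. Hence $\|P_t\|_{L^2_0\to L^2_0}=1$.
For the same reason $\int_0^\infty e^{-t}P_t\,dt$ is not compact, and neither is its
adjoint $(I+L)^{-1}$. Finally, if $T_\gamma(V)$ were finite, then linearization around
$\mu$ would give $\|P_t^*\|^2_{L^2_0\to L^2_0}\le1/2$ for large $t$. \qed

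\section{Discussion and open problems}

Two questions about the dimension are not settled here. The spiral needs three
dimensions. For $n\le2$, Theorem~\ref{thmHN} shows that the logarithmic Sobolev
inequality alone is insufficient, but we have not decided whether it suffices under the
condition $|\nabla^2V|\le C(1+|\nabla V|)$. By Theorem~\ref{thmenergy} this is a question
about the mean energy only.

Also, the examples in Theorem~\ref{thmopt} live in a dimension which depends on the
parameters. So Theorem~\ref{thmmain} is optimal among dimension-free bounds, and we do not
know the best bound in a fixed dimension for all values of the friction.

\appendix

\section{Toolbox}

The first lemma was used in Theorem~\ref{thmenergy}. It is a semigroup analogue of the
classical tightening of a defective logarithmic Sobolev inequality by a spectral
gap~\cite{BGL}.

\begin{Lem}\label{lemtight}
Let $(P_t)$ be a Markov semigroup with invariant probability measure $\mu$, satisfying
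\eqref{defective} and \eqref{L2}. Then for $t$ large enough,
$H_\mu(fP_t)\le\frac12H_\mu(f)$ for all $f$.
\end{Lem}

\begin{proof}
All integrals are with respect to $\mu$. Let $P=P_{t_1}$. By Legendre duality,
\eqref{defective} implies
\begin{equation}\label{dual}
\int e^{4Pg}\le C\Bigl(\int e^g\Bigr)^4\qquad\text{for bounded }g.
\end{equation}
By the same duality, it suffices to find $t$ such that $\int e^{2P_tu}\le1$ for all
bounded $u$ with $\int e^u=1$. Fix such a function; the constants below do not depend on
it. Set
\[
\hat u=\max(u,-2),\qquad s=-\int\hat u,\qquad\bar u=\hat u+s,\qquad
A=\{u>1\},\qquad p=\int_Ae^u\le1 .
\]
We have $s=\int(e^u-1-\hat u)$, and this integrand is at least $c(\hat u^2+e^u1_A)$. So
\begin{equation}\label{sbound}
0\le s\le2,\qquad\int\bar u=0,\qquad\int\bar u^2+p\le Cs .
\end{equation}

Let $u_1=u1_A$. We claim that
\begin{equation}\label{tail}
\int\bigl(e^{4Pu_1}-1\bigr)\le Cp .
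\end{equation}
We may assume $p>0$. Let $\pi=P1_A$, and apply \eqref{dual} to
$g=u_1+(\log p)1_{A^c}$, for which $\int e^g\le2p$. We get
$\int e^{4Pu_1}p^{4(1-\pi)}\le Cp^4$, hence $\int_{\pi\ge1/4}e^{4Pu_1}\le Cp$. At a point
$z$ where $\pi<1/4$, the restriction of $4P(z,\cdot)$ to $A$ has mass less than one.
There Jensen's inequality gives $e^{4Pu_1}\le1+4P(e^u1_A)$. Integrating this proves
\eqref{tail}.

Let $\varphi(r)=e^r-1-r$. Where $P\bar u\le4$ we have $\varphi(4P\bar u)\le C(P\bar u)^2$.
Elsewhere the bound $\bar u\le u_1+3$ gives $Pu_1>1$ and
$\varphi(4P\bar u)\le C(e^{4Pu_1}-1)$. By \eqref{sbound}, \eqref{tail} and the convexity
of $\varphi$,
\[
\int\varphi(4P_t\bar u)\le\int\varphi(4P\bar u)\le Cs\qquad(t\ge t_1).
\]
For each $\eps>0$ there is $C_\eps$ such that
$\varphi(2r)\le\eps\varphi(4r)+C_\eps r^2$ on $\R$. Choosing $\eps$ small, and then $t$
large by \eqref{L2}, we obtain $\int\varphi(2P_t\bar u)\le2s$. Since $u\le\bar u-s$,
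\[
\int e^{2P_tu}\le e^{-2s}\Bigl(1+\int\varphi(2P_t\bar u)\Bigr)\le e^{-2s}(1+2s)\le1.\qedhere
\]
\end{proof}

The second lemma was used in Part~\ref{partIII}. Criteria of this kind are classical; what
we need is that the constant does not depend on the dimension.

\begin{Lem}\label{lemlsi}
Let $\lambda_0=1/150$, and let $R_0$ be large enough, depending only on $n$. Let $V$ be
smooth and satisfy \eqref{Vbounds}, with $V=|x|^2/2$ for $|x|\le R_0$ and
$\Delta V\le|x|^2/16$ for $|x|\ge R_0$. Then $\nu$ satisfies $\mathrm{LSI}(\lambda_0)$.
\end{Lem}

\begin{proof}
Write $\nu=Z^{-1}e^{-V}dx$, $B=B(0,R_0)$, $\mathcal D(u)=\int|\nabla u|^2d\nu$, and
$\Ent(g)=\int g\log(g/\int g\,d\nu)\,d\nu$. By \eqref{Vbounds}, $Z\le(4\pi)^{n/2}$, and
$\nu(B)\ge1/2$ for large $R_0$. We consider smooth functions $u$ which are constant
outside a compact set.

First let $u$ vanish for $|x|\le R_0/2$, with $\int u^2d\nu=1$, and set
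$\psi=Z^{-1/2}e^{-V/2}u$. For large $R_0$,
\[
\mathcal D(u)=\int|\nabla\psi|^2+\int\Bigl(\frac{|\nabla V|^2}4-\frac{\Delta V}2\Bigr)\psi^2
\ge\int|\nabla\psi|^2+\frac1{32}\int|x|^2\psi^2 .
\]
The Euclidean logarithmic Sobolev inequality gives
$\int\psi^2\log\psi^2\le\int|\nabla\psi|^2$. Also $V+\log Z+2\le2|x|^2$ on the support of
$\psi$. Hence
\begin{equation}\label{outer}
\Ent(u^2)+2\int u^2d\nu\le64\,\mathcal D(u).
\end{equation}

The measure $\nu$ conditioned to $B$ is a standard Gaussian conditioned to a convex set. It
satisfies the Poincar\'e and logarithmic Sobolev inequalities with constant $1$. So if $u$
is supported in $B$,
\begin{equation}\label{inner}
\Ent(u^2)\le2\mathcal D(u)+\log\frac1{\nu(B)}\int u^2d\nu\le2\mathcal D(u)+\int u^2d\nu .
\end{equation}

For general $u$, let $\tilde u$ be $u$ minus its $\nu$-average on $B$, so that
$\int_B\tilde u^2d\nu\le\mathcal D(u)$. Choose $\chi_1^2+\chi_2^2=1$ with $\chi_1$
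supported in $B$, $\chi_2=0$ for $|x|\le R_0/2$, and $|\nabla\chi_i|\le1_B$. Then
$\mathcal D(\chi_i\tilde u)\le4\mathcal D(u)$. Rothaus' lemma \cite[Lemma~5.1.4]{BGL}
states that $\Ent(u^2)\le\Ent(\tilde u^2)+2\int\tilde u^2d\nu$. Since $\Ent$ is
subadditive, \eqref{inner} for $\chi_1\tilde u$ and \eqref{outer} for $\chi_2\tilde u$ give
\[
\Ent(u^2)\le(8+3+256)\,\mathcal D(u)\le\frac2{\lambda_0}\,\mathcal D(u).\qedhere
\]
\end{proof}

\end{document}
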